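\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathfrak{D}}
\renewcommand{\u}{\mathbf{u}}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Isom}{Isom}

\title[The geography of irregular Sasaki-Einstein $5$-manifolds]{On the geography of irregular Sasaki-Einstein metrics in dimension~$5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

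\begin{document}

\begin{abstract}
We determine which triples of fundamental group, second Betti number and number of moduli occur for irregular Sasaki-Einstein structures on closed $5$-manifolds. Such a structure has at most $b_2-1$ complex moduli. For all $0\le d<k$, the connected sum of $k$ copies of $S^2\times S^3$ carries infinitely many families of non-toric irregular Sasaki-Einstein structures with exactly $d$ moduli.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with Sasaki-Einstein structures on closed connected manifolds of dimension $5$. The closure of the Reeb flow of such a structure is a compact torus, whose dimension is called the \emph{rank}. The structure is \emph{irregular} if its rank is at least two.

The first irregular examples are due to Gauntlett, Martelli, Sparks and Waldram \cite{GMSW}. They are toric, and by \cite{FOW,CFO} toric Sasaki-Einstein structures exist on every connected sum $k(S^2\times S^3)$. Much less is known in the non-toric case, where the closest earlier work is \cite{Su}. There S\"u\ss\ uses the K-stability criterion of Collins and Sz\'ekelyhidi \cite{CS} to exclude irregular structures on rational homology $5$-spheres. He also constructs one family of non-toric irregular structures, with $k-1$ parameters, on $k(S^2\times S^3)$ for every odd $k\neq3$. For even $k$ the singularities in his construction are not isolated. These results suggest the following questions.

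\begin{question}
Which simply connected $5$-manifolds admit non-toric irregular Sasaki-Einstein structures, and in how many families?
\end{question}
\begin{question}
How many moduli can an irregular structure have?
\end{question}
\begin{question}
Which fundamental groups occur, and how do they restrict the second Betti number and the number of moduli?
\end{question}

By a \emph{family} we always mean a full deformation class. That is, we use the equivalence relation on Sasaki-Einstein structures generated by isomorphisms and by paths which are continuous in the $C^\infty$-topology. We will see in Theorem~\ref{thm:moduli} that if one member of a family is irregular, then all are. The isomorphism classes in such a family are parametrised by a finite quotient of the moduli space $M_{0,d+3}$ of $d+3$ distinct points on $\PP^1$. We call its complex dimension $d$ the \emph{number of moduli}.

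To state the answer we name some groups. For coprime $n\ge2$ and $m\geq 1$ let $D(n,m)=\ZZ_n\rtimes\ZZ_{2m}$, where a generator acts by inversion. Let $Q_{8n}$, $O^*$ and $I^*$ be the generalised quaternion, binary octahedral and binary icosahedral groups. The groups of \emph{binary polyhedral type} are
\[
Q_8\rtimes\ZZ_{3m},\qquad O^*\times\ZZ_m,\qquad I^*\times\ZZ_m,
\]
with $m$ prime to $2$, $6$ and $30$, respectively. Here a generator of $\ZZ_{3m}$ acts with order $3$. The groups of \emph{polyhedral type} are their quotients $\ZZ_2^2\rtimes\ZZ_{3m}$, $S_4\times\ZZ_m$ and $A_5\times\ZZ_m$ by the central involution.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a group and let $k,d\geq0$ be integers. There is a family of irregular Sasaki-Einstein structures with exactly $d$ moduli on some closed $5$-manifold with $\pi_1\cong\Gamma$ and $b_2=k$ if and only if
\[d\le k-1\]
and $(\Gamma,k,d)$ appears in the following table.
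\begin{center}
\upshape
\begin{tabular}{lll}
\toprule
class & $\Gamma$ & further conditions\\
\midrule
I & cyclic, or $D(n,m)$ with $n$ odd & none\\
II & $D(n,m)$ with $n$ even & $k\ge2$\\
III & $Q_{8n}\times\ZZ_m$ with $\gcd(2n,m)=1$ & $k$ odd, $d=0$\\
IV & polyhedral type & $k\ge2$, $d\ge k-4$\\
V & binary polyhedral type & $k=1$, $d=0$\\
\bottomrule
\end{tabular}
\end{center}
Each of these triples is realised by infinitely many families of non-toric irregular structures, whose volumes tend to zero.
\end{theorem}

The groups in the table are exactly the quotients of fundamental groups of spherical $3$-manifolds. The inequality $d\le k-1$ contains the non-existence theorem of \cite{Su} as the case $k=0$. For the trivial group we obtain the following.

\begin{corollary}\label{cor:main}
A closed simply connected $5$-manifold admits a non-toric irregular Sasaki-Einstein structure if and only if it is diffeomorphic to $k(S^2\times S^3)$ with $k\ge1$. This manifold carries infinitely many families of such structures with exactly $d$ moduli for each $0\le d\le k-1$, and no irregular family with more moduli.
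\end{corollary}

For non-trivial $\Gamma$ we do not determine the diffeomorphism types.

As in \cite{Su}, we work with the polyhedral divisors of Altmann and Hausen \cite{AH}. Our examples have three multiple fibres, so that no Futaki invariant of a degeneration has to be estimated. For Fano varieties this idea goes back to \cite{Su13,IS}. Irregularity will follow from Hilbert's irreducibility theorem.

Section~\ref{sec:pdiv} collects the facts we need on polyhedral divisors and K-stability. In Section~\ref{sec:def} we describe the families of irregular structures. In Section~\ref{sec:non} we show that the conditions of Theorem~\ref{thm:main} are necessary. The examples with cyclic fundamental group are constructed in Section~\ref{sec:cyclic}, and the remaining ones in Section~\ref{sec:noncyclic}.

\section{Polyhedral divisors and K-stability}\label{sec:pdiv}
The cone over a Sasaki-Einstein $5$-manifold $L$, with its vertex added, is an isolated Fano cone singularity $X$, polarised by the Reeb field $\xi$. In particular, $X$ is a $\QQ$-Gorenstein log-terminal affine threefold. By \cite[Thm.~1.1]{CS} an isolated Fano cone singularity $(X,\xi)$ arises in this way, after rescaling $\xi$, if and only if it is K-stable. The Sasaki-Einstein structure is then unique up to isomorphism \cite{NS,DS}.

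Let $T$ be a two-dimensional algebraic torus with maximal compact subgroup $T_c$, character lattice $M$ and dual lattice $N$. Assume that $T$ acts effectively on $X$ and that $\xi\in N_\RR$. We recall the description of $X$ from \cite{AH,LS}, see also \cite[Sec.~4]{Su}. There is a polyhedral divisor $\D=\sum_y\D_y\cdot y$ on $\PP^1$ with
\[
\CC[X]=\bigoplus_{w\in\sigma^\vee\cap M}H^0\Big(\PP^1,\sum_y\lfloor\D_y(w)\rfloor\, y\Big).
\]
Here $\sigma$ is the closure of the Reeb cone, the $\D_y$ are rational polyhedra with tail cone $\sigma$, and $\Delta(w)=\min\langle w,\Delta\rangle$ for a polyhedron $\Delta$. The divisor is \emph{proper}, which means $\deg\D:=\sum_y\D_y\subsetneq\sigma$. It is unique up to automorphisms of $\PP^1$ and translations of the coefficients by lattice vectors with sum zero \cite[Cor.~8.12]{AH}. We write $X=X(\D)$.

Let $\rho_-,\rho_+\in N$ be the primitive generators of $\sigma$. We call $\rho_\pm$ \emph{free} if its ray does not meet $\deg\D$. The unbounded edges of $\D_y$ are $v_y^\pm+\RR_{\ge0}\rho_\pm$, and we call $v_y^-$ and $v_y^+$ the first and the last vertex. The \emph{multiplicity} $\mu(v)$ of a vertex is its order in $N_\QQ/N$. We set
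\[
\hat v=\mu(v)(v,1),\qquad \mu_y=\max\{\mu(v)\mid v\text{ a vertex of }\D_y\},\qquad \chi=2-\sum_y\Big(1-\frac1{\mu_y}\Big).
\]
A pair of lattice vectors is \emph{regular} if it extends to a lattice basis.

\begin{proposition}[{\cite{LS}, \cite[Sec.~4 and Prop.~5.1]{Su}}]\label{prop:fano}
Let $\D$ be proper. Then $X(\D)$ is a Fano cone singularity if and only if $\chi>0$ and there are $\u\in M_\QQ$ and $a_y\in\QQ$ with
\begin{equation}\label{eq:gor}
\langle\u,v\rangle=a_y-1+\frac1{\mu(v)},\qquad \langle\u,\rho\rangle=1,\qquad\sum_ya_y=2
\end{equation}
for all vertices $v$ of all $\D_y$ and all free $\rho\in\{\rho_-,\rho_+\}$. The \emph{canonical weight} $\u$ then lies in the interior of $\sigma^\vee$. The singularity is isolated if and only if the following hold.
\begin{enumerate}
\item For every bounded edge $\overline{vv'}$ of a coefficient, the pair $\hat v,\hat v'$ is regular.
\item If $\rho_\pm$ is free, then the pair $(\rho_\pm,0),\hat v_y^\pm$ is regular for every $y$.
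\item If $\rho_\pm$ is not free, then there are $z\ne z'$ such that $v_y^\pm\in N$ for $y\neq z,z'$ and the pair $\hat v_z^\pm$, $\mu(v_{z'}^\pm)\big(\sum_{y\ne z}v_y^\pm,-1\big)$ is regular.
\end{enumerate}
\end{proposition}

From now on $X(\D)$ is an isolated Fano cone singularity. Let $\delta$ generate $\u^\perp\cap N$, and call an edge \emph{flat} if it is parallel to $\delta$. Along the boundary of $\D_y$ the function $\u$ first decreases and then increases. So by \eqref{eq:gor} the multiplicities increase strictly up to $\mu_y$, stay constant along at most one flat edge, and then decrease strictly. In particular, only the first and the last vertex can be integral. For a flat edge regularity gives $\hat v'-\hat v=\pm(\delta,0)$.

\begin{definition}
A point $y$ is \emph{special} if $\D_y$ is not a lattice translate of $\sigma$. A special point is \emph{multiple} if $\mu_y>1$ and \emph{simple} otherwise. We denote by $r$ the number of special points, by $e$ the number of simple points, by $s$ the total number of bounded edges at the multiple points, and by $h$ the number of free rays.
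\end{definition}

There are at most three multiple points, since $\chi>0$. The coefficient at a simple point is a lattice translate of $\conv\{0,\delta\}+\sigma$. The $T$-action extends to an effective action of a $3$-torus if and only if $r\le2$, see \cite[Sec.~11]{AH}.

\begin{lemma}\label{lem:top}
The link $L$ of $X(\D)$ has $b_2(L)=e+s+h-1$. Its fundamental group is generated by a central homomorphic image $\{t^v\mid v\in N\}$ of $N$ and elements $b_y$ for $y$ in the support of $\D$, with defining relations
\[
\prod_yb_y=1,\qquad t^{\mu(v)v}b_y^{\mu(v)}=1\ \ (v\text{ a vertex of }\D_y),\qquad t^\rho=1\ \ (\rho\text{ free}).
\]
\end{lemma}
\begin{proof}
Let $S$ be the support of $\D$. Up to codimension two, the complement of $T\times(\PP^1\setminus S)$ in the smooth variety $X\setminus\{0\}$ consists of one prime divisor for each vertex over $S$ and one for each free ray \cite{PS}. These $|S|+e+s+h$ divisors generate $\Cl(X)$, and the units of $T\times(\PP^1\setminus S)$ give $|S|+1$ independent relations. Since $\Cl(X)\cong H^2(L,\ZZ)$ by \cite[Lem.~2.3]{Su}, the first claim follows. The fundamental group is that of $T\times(\PP^1\setminus S)$ modulo the meridians of these divisors. This is the stated presentation, cf.\ \cite[Thm.~3.4]{LLM}.
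\end{proof}

For a polyhedron $\Delta\subsetneq\sigma$ with tail cone $\sigma$, and $\zeta$ in the interior of $\sigma$, set
\[V_\Delta(\zeta)=\int_{\sigma^\vee}\Delta(w)\exp(-\langle w,\zeta\rangle)\,dw.\]
The weight space of $w$ in $\CC[X]$ has dimension $(\deg\D)(w)+O(1)$. Hence $V_{\deg\D}$ is, up to a universal factor, the volume functional of \cite{MSY}. If $w_0,\dots,w_n$ generate the consecutive rays of the normal fan of $\Delta$ and $l_j=\langle w_j,\zeta\rangle$, then integration gives
\begin{equation}\label{eq:vol}
V_\Delta(\zeta)=\sum_{j=1}^n|\det(w_{j-1},w_j)|\left(\frac{\Delta(w_{j-1})}{l_{j-1}^2l_j}+\frac{\Delta(w_j)}{l_{j-1}l_j^2}\right).
\end{equation}
The function $V_{\deg\D}$ is strictly convex and proper on the open segment $[\u=1]\cap\operatorname{int}\sigma$. We denote its minimiser by $\xi_\D$.

A point $y\in\PP^1$ is \emph{admissible} if for every $w\in\sigma^\vee\cap M$ at most one of the numbers $\D_z(w)$ with $z\neq y$ is not an integer.

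\begin{theorem}[{\cite[Prop.~4.3 and Thm.~4.10]{Su}}]\label{thm:kstab}
The pair $(X(\D),\xi)$ is K-stable if and only if $\xi$ is a multiple of $\xi_\D$ and, for every admissible $y$, the degeneration to the toric variety of the cone spanned by $\sigma\times\{0\}$, $\D_y\times\{1\}$ and $(\sum_{z\neq y}\D_z)\times\{-1\}$ has positive Futaki invariant.
\end{theorem}

These conditions involve only the coefficients of $\D$ and not the position of the points.

\begin{corollary}\label{cor:three}
If $\D$ has three multiple points, then $(X(\D),\xi_\D)$ is K-stable.
\end{corollary}
\begin{proof}
Given $y$, choose two multiple points $z,z'\neq y$. On a small open cone adjacent to $\u$, the functions $\D_z(\cdot)$ and $\D_{z'}(\cdot)$ are given by vertices $v$ and $v'$ of maximal multiplicity. The conditions $\langle w,v\rangle\in\ZZ$ and $\langle w,v'\rangle\in\ZZ$ define two proper subgroups of finite index in $M$. These do not cover $M$, and every coset of their intersection meets the open cone. Hence $y$ is not admissible.
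\end{proof}

\section{Deformations of irregular Sasaki-Einstein structures}\label{sec:def}
We first show that the contact form cannot change in an irregular family. The use of algebraicity in the proof is borrowed from \cite{DS}.

\begin{lemma}\label{lem:path}
If one member of a family of Sasaki-Einstein structures on $L$ is irregular, then the contact forms of all members are diffeomorphic.
\end{lemma}
\begin{proof}
Consider a continuous path $(g_\tau,\eta_\tau,\xi_\tau)$ near an arbitrary parameter, say $\tau=0$. Let $H=\Isom(g_0)$, with Lie algebra $\mathfrak h$. By Ebin's slice theorem \cite{Eb}, after applying a continuous path of diffeomorphisms we have $\Isom(g_\tau)\subset H$ for small $\tau$. Then $\xi_\tau$ is a continuous path in $\mathfrak h$.

The Reeb field of a Sasaki-Einstein structure has algebraic coordinates with respect to the lattice of the torus it generates \cite{MSY}. So the image of our path in the metric space $\mathfrak h/H$ is countable and connected, hence a point. Thus $\xi_\tau$ is the image of $\xi_0$ under an isometry of $g_0$. In particular, the rank is constant along every path, and all members of the family are irregular.

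Now $g_0$ has non-closed geodesics, so its cone is not flat. By Gallot's theorem \cite{Ga} the cone is locally irreducible, and its restricted holonomy is $SU(3)$. Its parallel complex structure is therefore unique up to sign. This gives $\xi_\tau=\pm\xi_0$, and $\xi_\tau=\xi_0$ by continuity.

For small $\tau$ the segment from $\eta_0$ to $\eta_\tau$ consists of contact forms which are invariant under the torus generated by $\xi_0$. The equivariant version of Gray's theorem gives an equivariant diffeomorphism $\psi$ with $\psi^*\eta_\tau=f\eta_0$. Evaluating on $\xi_0$ shows $f=1$.
\end{proof}

The holonomy argument also shows that isometric irregular structures are isomorphic or conjugate. So our moduli are moduli of Einstein metrics as well.

We say that two polyhedral divisors have the same \emph{type} if they differ only by the position of the (distinct) points and by lattice translations of the coefficients with sum zero. The next lemma is in the spirit of the classifications by isotropy data in \cite{Ka,No}.

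\begin{lemma}\label{lem:type}
Consider a Sasaki-Einstein structure of rank two whose Reeb field generates $T_c$. The type of its polyhedral divisor $\D$ is determined by the contact form $\eta$.
\end{lemma}
\begin{proof}
The form $\eta$ determines the $T_c$-action. The Reeb cone is $\{\zeta\mid\eta(\zeta)>0\}$, and $V_{\deg\D}(\zeta)$ is a universal multiple of $\int_L\eta(\zeta)^{-3}\eta\wedge(d\eta)^2$, see \cite{MSY}. Since the Laplace transform is injective, $\eta$ determines $\sigma$ and $\deg\D$. It remains to recover the special coefficients up to lattice translation. For this we may use the complex isotropy representations on $\ker\eta$, since they are determined by $d\eta$.

By \cite[Sec.~7 and 10]{AH}, the $T$-orbits in $X$ which are fixed neither by $\rho_-$ nor by $\rho_+$ correspond to the bounded faces of the coefficients. Near such an orbit, $X$ is equivariantly biholomorphic to the toric variety of the cone over this face in $N_\RR\times\RR$.

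Hence the non-integral vertices $v$ correspond to the connected components of the set of points of $L$ with finite non-trivial stabiliser. This stabiliser has order $\mu(v)$. The class of $v$ in $T_c=N_\RR/N$ is its unique element which acts on the normal line by $\exp(2\pi i/\mu(v))$.

The bounded edges $\overline{vv'}$, which we orient from $\rho_-$ towards $\rho_+$, correspond to the circle orbits in $L$ fixed neither by $\rho_-$ nor by $\rho_+$. The stabiliser has Lie algebra $\RR(v'-v)$. Since $(v'-v,0)=\hat v'/\mu(v')-\hat v/\mu(v)$, the element $v'-v$ acts on the normal space with weights $1/\mu(v')$ and $-1/\mu(v)$. The two weight lines are tangent to the divisors of $v$ and $v'$, and their generic stabilisers have orders $\mu(v)$ and $\mu(v')$, respectively. This determines the vector $v'-v$. It also determines which of the components above, if any, belongs to $v$ and which to $v'$.

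Consecutive bounded edges always meet in a non-integral vertex. So these data assemble uniquely to the special coefficients, up to lattice translation.
\end{proof}

\begin{theorem}\label{thm:moduli}
Consider the family of an irregular Sasaki-Einstein structure on a closed $5$-manifold. If its cone is toric, then the family consists of one isomorphism class, and we set $d=0$.

Otherwise the structure has rank two and its polyhedral divisor has $r\geq3$ special points. Let $W\subset S_r$ be the group of permutations which preserve the coefficients up to lattice translation. Then moving the special points defines a continuous bijection from $M_{0,r}/W$ onto the set of isomorphism classes in the family. In particular, $d=r-3$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:path} we may assume that all members have the same contact form. In rank three this form determines the moment cone, and hence $(X,\xi)$. In rank two all members have the same type by Lemma~\ref{lem:type}, and for $r\le2$ the type determines $(X,\xi)$. This settles the toric case.

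Let $r\ge3$. For $b\in B=M_{0,r}$ let $X_b$ be the cone of the given type with special points $b$. By Theorem~\ref{thm:kstab} every $(X_b,\xi)$ carries a Sasaki-Einstein structure, and we have seen that every member of the family is one of these. An isomorphism between two of them induces an automorphism of $N$ which fixes $\xi$. This is the identity, since $\xi$ lies on no rational line. By \cite[Cor.~8.12]{AH} the structures of $b$ and $b'$ are therefore isomorphic if and only if $b'\in Wb$.

Placing the coefficients along sections of $\PP^1\times B\to B$ gives a flat affine $T$-equivariant family with fibres $X_b$. It is smooth outside the vertices. Near any $b_0$, the links in an equivariant embedding give a smooth $T_c$-equivariant deformation of the transversely holomorphic structure of the Reeb foliation. As $r\geq3$, the torus $T_c$ is maximal.

By \cite[Cor.~3]{vC}, a Sasaki-Einstein structure deforms along every small deformation of this kind which is equivariant for a maximal torus. One only has to change the transverse K\"ahler potential and the Reeb field within $N_\RR$, and neither changes the cone $X_b$. So near $b_0$ the Sasaki-Einstein structures of the $X_b$ can be chosen to depend continuously on $b$. Since $B$ is connected, all of them belong to the family.
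\end{proof}

\section{Non-existence of irregular Sasaki-Einstein metrics}\label{sec:non}
In this section we fix an irregular Sasaki-Einstein structure on $L$ with $d$ moduli, and we write $\Gamma=\pi_1(L)$ and $k=b_2(L)$.

Assume first that the cone is toric. Then $d=0$, and $k\geq1$ because simplicial cones give quasi-regular structures \cite[Ex.~4.9]{Su}. The group $\Gamma$ is a quotient of $\ZZ^3$ by a subgroup containing a regular pair, so it is cyclic. The conditions of Theorem~\ref{thm:main} hold in this case. From now on we assume that the cone is $X(\D)$ with $r\ge3$, and that $\xi_\D$ is irrational.

\begin{proposition}\label{prop:bound}
We have $d\le k-1$.
\end{proposition}
\begin{proof}
Let $j=r-e\le3$ be the number of multiple points. Lemma~\ref{lem:top} and Theorem~\ref{thm:moduli} give
\[k-1-d=s+h+1-j.\]
This is non-negative for $j\le1$.

Let $j=3$. If $\rho_-$ is not free, then by Proposition~\ref{prop:fano}(3) some multiple point has an integral first vertex. So there is a bounded edge along which the multiplicity increases. Likewise, if $\rho_+$ is not free, then there is one along which it decreases. Hence $s\ge2-h$, as required.

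For $j=2$ we only have to exclude $s=h=0$. In this case $e\geq1$ and there is a rational $v$ with
\[\deg\D=\conv\{v,v+e\delta\}+\sigma,\qquad\sigma=\pos(v,v+e\delta).\]
The linear involution which exchanges $v$ and $v+e\delta$ preserves $\deg\D$, $\u$ and the Lebesgue measure. It therefore fixes $\xi_\D$. So $\xi_\D$ is a multiple of $2v+e\delta$, which contradicts irregularity.
\end{proof}

We call the fundamental groups of spherical $3$-manifolds \emph{spherical groups}. By the classical theory \cite{Mi,Or}, the non-cyclic ones are the groups $D(n,m)$ with $m$ even and the groups of classes III and V. They are also exactly the Seifert groups
\begin{equation}\label{eq:seifert}
\langle t,b_1,b_2,b_3\mid t\text{ central},\ b_1b_2b_3=t^{p_i}b_i^{q_i}=1\rangle
\end{equation}
with $q_i\geq2$, $\gcd(p_i,q_i)=1$, $\sum1/q_i>1$ and $\sum p_i/q_i\neq0$. If some $q_i$ equals $1$, then \eqref{eq:seifert} is cyclic.

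\begin{lemma}\label{lem:groups}
Every quotient of a spherical group belongs to one of the classes I--V.
\end{lemma}
\begin{proof}
A normal subgroup of a product of groups of coprime orders is a product. The non-cyclic quotients of $Q_{8n}$ are the groups $Q_{8n'}$ with $n/n'$ odd and the dihedral groups of order $2n'$ with $1<n'\mid2n$. The proper non-cyclic quotients of $O^*$ and $I^*$ are $S_4$, $S_3$ and $A_5$. For odd $m$ the group $D(n,m)$ is the product of $\ZZ_m$ and the dihedral group of order $2n$. This settles $Q_{8n}\times\ZZ_m$, $O^*\times\ZZ_m$ and $I^*\times\ZZ_m$.

A normal subgroup with non-cyclic quotient in $D(n,m)$, $n$ odd, lies in $\ZZ_n\times\ZZ_m$, and the quotient is some $D(n',m')$. In $Q_8\rtimes\ZZ_{3m}$ such a subgroup lies in $\{\pm1\}\times\ZZ_m$, and the quotient is of class IV or V.
\end{proof}

\begin{lemma}\label{lem:noncyclic}
If $\Gamma$ is not cyclic, then both rays are free, there are three multiple points, and $\Gamma$ is a quotient of a spherical group. In particular, $d=e$ and $k=e+s+1$.
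\end{lemma}
\begin{proof}
Let $G$ be the group obtained from the presentation in Lemma~\ref{lem:top} by omitting the relations of $\rho_+$ and of all vertices other than the first ones. Then $\Gamma$ is a quotient of $G$. A generator $b_y$ with $v_y^-\in N$ can be eliminated.

If $\rho_-$ is not free, then $G$ is the quotient of $N\times\ZZ$ by the regular pair in Proposition~\ref{prop:fano}(3), and so it is cyclic. If $\rho_-$ is free, then $G$ has the form \eqref{eq:seifert}, where $t$ generates $N/\ZZ\rho_-$ and the $q_i$ are multiplicities of first vertices. Here $\gcd(p_i,q_i)=1$ by Proposition~\ref{prop:fano}(2), and $\sum1/q_i>1$ since $\chi>0$. Moreover $\sum p_i/q_i\neq0$ since $\rho_-$ is free. As $G$ is not cyclic, all three $q_i$ are at least $2$. The same argument applies to $\rho_+$.
\end{proof}

\begin{proposition}\label{prop:nec}
The triple $(\Gamma,k,d)$ appears in the table of Theorem~\ref{thm:main}.
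\end{proposition}
\begin{proof}
By the two lemmas it remains to verify the further conditions in classes II--V. We may assume that $\D$ is supported in the special points, and we denote the multiple ones by $y_1,y_2,y_3$. We use the index $i$ in place of $y_i$. Choose coordinates with
\[N=\ZZ^2,\qquad\delta=(1,0),\qquad\u=(0,1/\iota),\qquad\rho_\pm=(x_\pm,\iota).\]
Put $\ell=x_+-x_-$, so that $t^{\ell\delta}=1$ in $\Gamma$. Let $Z$ be the image of $N$ in $\Gamma$, and let $g_i$ be the greatest common divisor of the multiplicities at $y_i$. Then
\[\Gamma/Z=\langle b_1,b_2,b_3\mid b_1b_2b_3=b_i^{g_i}=1\rangle\]
is isomorphic to a finite subgroup of $SO(3)$.

\smallskip\noindent\emph{Step 1. In classes III and V the element $t^\delta$ has even order, and there are no flat edges.}
These groups contain $Q_8$, which does not embed into $SO(3)$. So $Z$ contains the central involution of $Q_8$, and this involution is a commutator. By \eqref{eq:gor} the assignment $t^v\mapsto\langle\u,v\rangle$, $b_y\mapsto-a_y$ defines a homomorphism $\Gamma\to\QQ/\ZZ$. Hence the involution equals $t^v$ for some $v$ with $\langle\u,v\rangle\in\ZZ$. Such a $v$ lies in $\ZZ\delta+\ZZ\rho_-$, so the involution is a power of $t^\delta$. A flat edge would give $t^\delta=1$. In particular, $d=e=0$.

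\smallskip\noindent\emph{Step 2. In class III the number $k$ is odd.}
By Step 1, $\ell$ is even. Let $s_i$ be the number of bounded edges of $\D_i$, and consider the sequence
\[(\rho_-,0),\ \hat v_i^-,\ \dots,\ \hat v_i^+,\ (\rho_+,0),\]
which has $s_i+2$ steps. By \eqref{eq:gor} the linear form $(\u,1-a_i)$ equals $1$ on all its terms. Let $\Lambda\cong\ZZ^2$ be the kernel of this form in $N\times\ZZ$. The differences of the terms lie in the kernel $\Lambda'$ of the homomorphism $\Lambda\to\Gamma$, $(v,j)\mapsto t^vb_i^j$. As $(\delta,0)\in\Lambda$, the index of $\Lambda'$ is even. So the image of $\Lambda'$ in $\Lambda/2\Lambda$ has at most two elements.

Thus the sequence takes at most two values modulo $2$. Consecutive terms differ modulo $2$ by regularity, whereas the first and the last term agree. Hence every $s_i$ is even, and $k=s+1$ is odd.

\smallskip\noindent\emph{Step 3. In class IV we have $d\ge k-4$, and in class V we have $k=1$.}
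Here $\Gamma/Z$ surjects onto $A_4$, $S_4$ or $A_5$. So up to order $(g_1,g_2,g_3)$ is $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Since $g_i\mid\mu_i$ and $\chi>0$, we obtain $\mu_i=g_i$. Hence all bounded edges are flat, and $k-1-d=s\le3$. In class V, Step 1 gives $e=s=0$.

\smallskip\noindent\emph{Step 4. In classes II and IV we have $k\geq2$.}
These groups contain $\ZZ_2^2$. Suppose that $k=1$, that is $e=s=0$. Then $\Gamma=G/\langle t^{\ell\delta}\rangle$, with $G$ as in the proof of Lemma~\ref{lem:noncyclic}. The spherical group $G$ has non-cyclic Sylow $2$-subgroups, so it is of class III or V. Its centre is the product of $\ZZ_2$ and a group of odd order. We will show that $\ell$ is even. Then $t^{\ell\delta}$ has odd order in $G$, so the Sylow $2$-subgroups of $\Gamma$ are generalised quaternion groups. This contradicts $\ZZ_2^2\subset\Gamma$.

If $\iota$ is even, then $x_-$ and $x_+$ are odd and we are done. Let $\iota$ be odd. The quotient of $G$ by its centre has order divisible by $4$. It is also a quotient of the triangle group of $(\mu_1,\mu_2,\mu_3)$, which has order $2/\chi$. So the triple is not of the form $(2,2,\text{odd})$. For all other triples $1/\chi$ is even and divisible by each $\mu_i$.

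Write $\hat v_i=(p_i,c_i,\mu_i)$ for the unique vertex at $y_i$. Summing \eqref{eq:gor} gives
\[\sum_i\frac{c_i}{\chi\mu_i}=\iota.\]
So for some $i$ both $c_i$ and $1/(\chi\mu_i)$ are odd, and then $\mu_i$ is even. Modulo $2$ we get $\hat v_i\equiv(p_i,1,0)$ and $(\rho_\pm,0)\equiv(x_\pm,1,0)$. Regularity forces $x_-\equiv p_i+1\equiv x_+$, and $\ell$ is even.
\end{proof}

\section{Non-toric irregular families with cyclic fundamental group}\label{sec:cyclic}
Our aim in this section is the following result.

\begin{theorem}\label{thm:cyclic}
Let $m\geq1$ and $0\le d\le k-1$. There are infinitely many families of non-toric irregular Sasaki-Einstein structures with $\pi_1\cong\ZZ_m$, $b_2=k$ and $d$ moduli, whose volumes tend to zero.
\end{theorem}

We start with a criterion for irregularity, which will be used again in Section~\ref{sec:noncyclic}. From now on $N=\ZZ^2$ and $\delta=(1,0)$, and we write $V_\Delta(x)$ for $V_\Delta((x,1))$.

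\begin{lemma}\label{lem:hilbert}
Let $\tau$ run through an infinite arithmetic progression of positive integers. Let $X(\D^\tau)$ be isolated Fano cone singularities with three multiple points and a fixed canonical weight $(0,1/\iota)$, $\iota>0$. Assume that $\deg\D^\tau=\conv(A)+\pos(A')$, where $A$ and $A'$ are fixed finite lists of vectors of the form $(\alpha\tau+\alpha',\gamma)$ with $\alpha,\alpha',\gamma\in\QQ$. Let $\Delta$ be the polyhedron obtained on replacing each of these vectors by $(\alpha,\gamma/\iota)$.

If $\Delta$ has a two-dimensional tail cone and $V_\Delta(x)$ has an irrational minimiser, then for infinitely many $\tau$ the link of $X(\D^\tau)$ carries a non-toric irregular Sasaki-Einstein structure. The volumes tend to zero, so these structures lie in infinitely many families.
\end{lemma}
\begin{proof}
The Sasaki-Einstein structures exist by Corollary~\ref{cor:three}, and they are non-toric since $r\geq3$. Let $\Delta_\tau$ be the image of $\deg\D^\tau$ under $(p,c)\mapsto(p/\tau,c/\iota)$. A change of variables gives
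\[V_{\deg\D^\tau}((\tau x,\iota))=\frac1{\iota\tau}V_{\Delta_\tau}(x).\]
So $\xi_{\D^\tau}=(\tau x_\tau,\iota)$, where $x_\tau$ minimises $V_{\Delta_\tau}$. By dominated convergence $V_{\Delta_\tau}\to V_\Delta$ pointwise. By strict convexity $x_\tau$ converges to the minimiser $x_\infty$ of $V_\Delta$, and the minima converge too. Hence the volumes tend to zero. Within a family the volume is constant by Lemma~\ref{lem:path}.

For large $\tau$ the combinatorial type of $\Delta_\tau$ is constant, and \eqref{eq:vol} shows that $V_{\Delta_\tau}(x)\in\QQ(\tau,x)$. Let $F\in\QQ[\tau,x]\setminus\{0\}$ be the numerator of its derivative in $x$. Then $(\tau,x_\tau)$ is a zero of some irreducible factor of $F$.

A factor of degree $0$ in $x$ accounts for only finitely many $\tau$. The same holds for a factor of degree $1$, because a finite limit at infinity of a function in $\QQ(\tau)$ is rational, whereas $x_\infty$ is not. By Hilbert's irreducibility theorem \cite[Ch.~9]{Se}, for infinitely many $\tau$ in the progression all other factors keep their degree and stay irreducible in $\QQ[x]$. For all large $\tau$ of this kind, $x_\tau$ is irrational.
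\end{proof}

Now fix $m,k,d$ as in Theorem~\ref{thm:cyclic}. Put $n=k-1-d$ and $q_j=2j+3$ for $0\le j\le n$. For integers $p,p',c_0,\dots,c_n$ set
\[
x_-=\frac{2c_0+3(2p+1)}5,\qquad x_+=\frac{2c_n+q_n(2p'+2d+1)}{q_n+2},
\]
and $\sigma=\pos((x_-,m),(x_+,m))$. We consider the polyhedral divisor $\D$ with coefficients
\begin{align*}
\D_{y_1}&=\conv\{(p,0),\ \tfrac12(1,-m)\}+\sigma,\\
\D_{y_2}&=\conv\{\tfrac12(1,m),\ (p',m)\}+\sigma,\\
\D_{y_3}&=\conv\{\tfrac1{q_0}(c_0,m),\ \dots,\ \tfrac1{q_n}(c_n,m)\}+\sigma,\\
\D_{z_1}=\dots=\D_{z_d}&=\conv\{(0,0),\ (1,0)\}+\sigma.
\end{align*}
We abbreviate
\[
K=30m(q_n+2),\qquad R=c_0+4-2p,\qquad\lambda_j=\tfrac12(c_{j-1}q_j-c_jq_{j-1})\quad(1\le j\le n).
\]

\begin{lemma}\label{lem:param}
There are $p,c_0,\dots,c_n$ and an infinite arithmetic progression of positive values $p'$ such that
\begin{enumerate}
\item the integers $2\lambda_j$, $2p-1$, $2p'-1$, $5x_-$ and $(q_n+2)x_+$ are prime to $K$,
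\item $2(p'-p)$ and $R+3(p'-p)$ are coprime,
\item $\lambda_n<\dots<\lambda_1<x_-$ and $2p-1<x_-<x_+<2p'-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first choose the $c_j$ and $p$ modulo each prime $\pi\mid K$. Take $c_0\equiv1$, and suppose inductively that $(c_{j-1},q_{j-1})\not\equiv(0,0)$. If $\pi\nmid q_{j-1}$, then we can choose $c_j$ with $2\lambda_j\not\equiv0$. If $\pi\mid q_{j-1}$, then $2\lambda_j\equiv c_{j-1}q_j\not\equiv0$ for every $c_j$. In both cases $(c_j,q_j)\not\equiv(0,0)$.

The numbers $2p-1$ and $5x_-$ are odd. For odd $\pi$ each of them vanishes for at most one residue of $p$, so there is a residue for which neither does. For $\pi=3$ the second one never vanishes, so we can also arrange $3\nmid R$. We lift these choices to integers.

Next we replace $c_j$ by $c_j+Cq_j^2+C'q_j$, where $C$ and $C'$ are multiples of $K$. This subtracts $Cq_{j-1}q_j$ from $\lambda_j$, so $\lambda_n<\dots<\lambda_1$ for large $C$. Increasing $C'$ leaves the $\lambda_j$ unchanged and makes $x_-$ larger than all $\lambda_j$ and than $2p-1$. We still have $3\nmid R$, and in particular $R\neq0$.

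Finally we choose $p'$ modulo each prime $\pi\mid KR$. For $\pi=2$ we only need $R+p'-p$ to be odd. For odd $\pi\mid K$, condition (1) excludes at most two residues, since $(c_n,q_n)\not\equiv(0,0)$. For odd $\pi\mid R$ we have $\pi\geq5$, and condition (2) excludes only the residue of $p$. So (1) and (2) hold on an arithmetic progression. As $x_+/(2p')\to q_n/(q_n+2)$, the remaining inequalities hold for large $p'$.
\end{proof}

\begin{lemma}\label{lem:cyc-iso}
For these parameters $X(\D)$ is an isolated Fano cone singularity with canonical weight $(0,1/m)$. It has three multiple points and $d$ simple points, and its link has $b_2=k$.
\end{lemma}
\begin{proof}
Direct the segments between consecutive listed points of $\D_{y_1}$, $\D_{y_2}$ and $\D_{y_3}$ upwards. They are positive multiples of $(2p-1,m)$, $(2p'-1,m)$ and $(\lambda_j,m)$, respectively. So by Lemma~\ref{lem:param}(3) the listed points are exactly the vertices, from the first to the last. The sums of the first and of the last vertices are
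\[\tfrac56(x_-,m)\qquad\text{and}\qquad\big(\tfrac12+\tfrac1{q_n}\big)(x_+,m).\]
Hence $\deg\D\subsetneq\sigma$, and neither ray is free.

The edges at the points $z_i$ are clearly regular. The other pairs in Proposition~\ref{prop:fano} are listed below, each with two of its maximal minors up to sign.
\[
\begin{array}{lll}
y_1: & (p,0,1),\ (1,-m,2) & 2p-1,\ \ m\\
y_2: & (1,m,2),\ (p',m,1) & 2p'-1,\ \ m\\
y_3: & (c_{j-1},m,q_{j-1}),\ (c_j,m,q_j) & 2\lambda_j,\ \ 2m\\
\rho_-: & (c_0,m,3),\ (2p+1,m,-2) & 5x_-,\ \ 5m\\
\rho_+: & (c_n,m,q_n),\ (2p'+2d+1,m,-2)\quad & (q_n+2)x_+,\ \ (q_n+2)m
\end{array}
\]
In each row the first minor is prime to $K$ and the second divides $K$. So all pairs are regular, the multiplicities are the displayed denominators, and the singularity is isolated.

The equations \eqref{eq:gor} are solved by $\u=(0,1/m)$, $a_{y_2}=a_{y_3}=1$ and $a_y=0$ otherwise. Moreover $\chi=1/q_n>0$. Finally $e=d$, $s=n+2$ and $h=0$, so $b_2=d+n+1=k$.
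\end{proof}

\begin{lemma}\label{lem:cyc-pi}
The link of $X(\D)$ has fundamental group $\ZZ_m$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:top} and write $t=t^{(1,0)}$ and $z=t^{(0,1)}$. The generators $b_{z_i}$ are trivial. The integral vertices at $y_1$ and $y_2$ give $b_1=t^{-p}$ and $b_2=t^{-p'}z^{-m}$. Hence $b_3=t^{p+p'}z^m$. The two vertices of multiplicity $2$ now give
\[z^m=t^{1-2p}=t^{1-2p'},\]
so $t^{2(p'-p)}=1$. The first vertex at $y_3$ gives $1=t^{c_0}z^mb_3^3=t^{R+3(p'-p)}$. By Lemma~\ref{lem:param}(2) we obtain $t=1$. Then $z^m=b_1=b_2=b_3=1$, and all relations are consequences of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
We apply Lemma~\ref{lem:hilbert} with $\tau=2p'$ and $\iota=m$. Put $q=q_n$ and $\theta=q/(q+2)$. The limit polyhedron is
\[
\Delta=\conv\big\{\big(0,\tfrac1q\big),\ \big(\tfrac12,\tfrac12+\tfrac1q\big)\big\}+\pos((0,1),(\theta,1)).
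\]
The rays of its normal fan are generated by $(1,0)$, $(-1,1)$ and $(-1,\theta)$, where $\Delta(\cdot)$ takes the values $0$, $1/q$ and $0$. By \eqref{eq:vol} we get
\[
V_\Delta(x)=\frac1{q(1-x)^2}\left(\frac1x+\frac{1-\theta}{\theta-x}\right)=\frac{\theta}{q\,x(1-x)(\theta-x)}.
\]
The minimiser is a root of $3x^2-2(1+\theta)x+\theta$. The discriminant of this polynomial is
\[4(1-\theta+\theta^2)=\frac4{(q+2)^2}\big((q+1)^2+3\big).\]
It is not a square, since $(q+1)^2<(q+1)^2+3<(q+2)^2$. So we obtain infinitely many non-toric irregular families. Their invariants are given by Lemmas~\ref{lem:cyc-iso} and \ref{lem:cyc-pi} and Theorem~\ref{thm:moduli}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A simply connected Sasaki-Einstein $5$-manifold with an effective $2$-torus of automorphisms is diffeomorphic to $S^5$ or to $k(S^2\times S^3)$, see \cite[Prop.~10.2.27]{BG}. The claim follows from Proposition~\ref{prop:bound}, the discussion of the toric case preceding it, and Theorem~\ref{thm:cyclic} for $m=1$.
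\end{proof}

\section{Non-toric irregular families with non-cyclic fundamental group}\label{sec:noncyclic}
By Lemma~\ref{lem:noncyclic}, the remaining examples must have two free rays and three multiple points. We first reduce their construction to congruence conditions.

\begin{definition}
A \emph{seed} consists of integers $\iota\ge1$, $e\ge0$ and $x_-\neq x_+$, rational numbers $\beta_1,\beta_2,\beta_3$ with sum $\iota$, and three finite chains of points $(p,q)\in\ZZ^2$ leading from $(x_-,0)$ to $(x_+,0)$, with the following properties.
\begin{enumerate}
\item[(S1)] Along the $i$-th chain, $q$ increases strictly up to a value $\mu_i\geq2$. Then there is at most one \emph{flat} step $(1,0)$, and then $q$ decreases strictly. Moreover $\chi=\sum1/\mu_i-1>0$.
\item[(S2)] The vectors $(p,\iota-\beta_iq,q)$ of the $i$-th chain are integral, and consecutive ones form regular pairs.
\end{enumerate}
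The points with $q>0$ are called \emph{inner}, and we denote their total number by $s+3$. The \emph{group of the seed} is generated by $b_1,b_2,b_3$ and central elements $t,z$. Its relations are $b_1b_2b_3=1$, the relations $t^pz^{\iota-\beta_iq}b_i^q=1$ for all points of the chains, and $t=1$ if $e>0$.
\end{definition}

A flat step also implies $t=1$. If $\beta_i\in\ZZ$, then a computation of minors shows that (S2) for consecutive points $(p,q)$ and $(p',q')$ is equivalent to
\begin{equation}\label{eq:reg}
\gcd(p'-p,\,q'-q)=1\qquad\text{and}\qquad\gcd(pq'-p'q,\,\iota)=1.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $(P_i,\mu_i)$ be the first highest point of the $i$-th chain, and put
\[\ell=x_+-x_-,\qquad\nu=\frac2\chi\sum_i\frac{P_i}{\mu_i}-2x_-.\]
Then $t^\ell=t^\nu=1$ in the group of the seed.
\end{lemma}
\begin{proof}
The end points give $t^{x_\pm}z^\iota=1$, so $t^\ell=1$. The quotient by the central subgroup $\langle t,z\rangle$ is a quotient of the triangle group of $(\mu_1,\mu_2,\mu_3)$. The order $2/\chi$ of the triangle group is divisible by each $\mu_i$. The map $g\mapsto g^{2/\chi}$ is a power of the transfer, hence a homomorphism. Apply it to $b_1b_2b_3=1$ and use the relations of the points $(P_i,\mu_i)$. Since $\sum(\iota/\mu_i-\beta_i)=\iota\chi$, this gives $t^{\nu+2x_-}z^{2\iota}=1$. Hence $t^\nu=1$.
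\end{proof}

\begin{proposition}\label{prop:seed}
For every seed with group $\Gamma$ there are infinitely many families of non-toric irregular Sasaki-Einstein structures with $\pi_1\cong\Gamma$, $b_2=e+s+1$ and $e$ moduli, whose volumes tend to zero.
\end{proposition}
\begin{proof}
We will change only the first coordinates of the points, always keeping the flat steps equal to $(1,0)$. For a flat step, (S2) does not depend on $p$. For any other step one of the minors is $\iota(q'-q)\neq0$. Let $K>0$ be a common multiple of these minors and of $\ell$. Then (S2) depends only on the first coordinates modulo $K$.

We first move the inner points by multiples of $K$. Since $t^\ell=1$, this does not change the group. Let $C$ be a large multiple of $K$. Subtract $Cq(\mu_i-q)$ from $p$ on the rising part of each chain, and add it on the falling part. Afterwards $p$ is a strictly convex function of $q$ on the rising part and a strictly concave one on the falling part. Adding $Kq$ to $p$ along the third chain, if necessary, we also achieve $2\nu-\ell\neq0$.

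Now we stretch the seed by a parameter $\tau>0$. Add $\tau(1-q/\mu_i)$ to $p$ on the falling part of each chain, including its end point. Then add $\chi\tau q/4$ to $p$ along the whole third chain. We let $\tau$ run through the multiples of an integer so divisible that all these summands are multiples of $K(2\nu-\ell)$. The result is again a seed. In it $\ell$ and $\nu$ are replaced by $\ell+\tau$ and $\nu+\tau/2$, so $2\nu-\ell$ is unchanged. By Lemma~\ref{lem:transfer} the relation $t^{2\nu-\ell}=1$ holds both before and after stretching. Hence the group is still $\Gamma$.

For large $\tau$, the slopes $\Delta p/\Delta q$ on the falling part of a chain are smaller than those on its rising part. So each chain is the sequence of vertices of a convex polygon. Let $\sigma=\pos((x_-,\iota),(x_++\tau,\iota))$. Let $\D^\tau_{y_i}$ be the slice at height $1$ of the cone spanned by the vectors $(p,\iota-\beta_iq,q)$ of the stretched $i$-th chain. It has tail cone $\sigma$. Its vertices are the points $(p/q,\iota/q-\beta_i)$ with $q>0$, and they have multiplicity $q$. We complete $\D^\tau$ by $e$ coefficients $\conv\{0,\delta\}+\sigma$.

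Rescale as in Lemma~\ref{lem:hilbert} and let $\tau\to\infty$. The tail cone tends to $\sigma_\infty=\pos((0,1),(1,1))$. The vertices of multiplicity $\mu_i$ at $y_i$ tend to a point $u_i$, and $u_1+u_2+u_3=(\chi/4,\chi)$. A vertex of multiplicity $q$ tends to $u_i+(1/q-1/\mu_i)(0,1)$ on the rising part and to $u_i+(1/q-1/\mu_i)(1,1)$ on the falling part. Hence the limit polyhedron is
\[\Delta=(\chi/4,\chi)+\sigma_\infty.\]
It lies in the interior of $\sigma_\infty$. So for large $\tau$ the divisor $\D^\tau$ is proper and both rays are free.

The equations \eqref{eq:gor} are solved by $\u=(0,1/\iota)$, $a_{y_i}=1-\beta_i/\iota$ and $a_y=0$ otherwise. By (S2) and Proposition~\ref{prop:fano}, $X(\D^\tau)$ is an isolated Fano cone singularity. By Lemma~\ref{lem:top} its link has fundamental group $\Gamma$ and $b_2=e+s+1$. Finally, \eqref{eq:vol} gives
\[
V_\Delta(x)=\frac\chi4\left(\frac1{x^2(1-x)}+\frac3{x(1-x)^2}\right)=\frac\chi4\cdot\frac{1+2x}{x^2(1-x)^2}.
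\]
The minimiser is the root $(\sqrt{13}-1)/6$ of $3x^2+x-1$. The claim follows from Lemma~\ref{lem:hilbert} and Theorem~\ref{thm:moduli}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The conditions are necessary by Section~\ref{sec:non}. For cyclic groups they are sufficient by Theorem~\ref{thm:cyclic}. By Proposition~\ref{prop:seed} it remains to find, for every other triple in the table, a seed with group $\Gamma$, $e=d$ and $s=k-1-d$.

\smallskip\noindent\emph{(a) Non-cyclic spherical groups with $k=1$.}
Write $\Gamma$ in the form \eqref{eq:seifert}. Take $\iota=1$, $\beta=(1,0,0)$, $x_-=0$ and $x_+=|\Gamma|q_1q_2q_3$. Let $(p_i,q_i)$ be the only inner point of the $i$-th chain. Then \eqref{eq:reg} holds. The end points give $z=1$ and the redundant relation $t^{x_+}=1$, so the group of the seed is $\Gamma$. This covers class V, and the case $k=1$ for $D(n,m)$ with $m$ even.

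\smallskip\noindent\emph{(b) Class III with $k=2j+1$.}
Here we may take $q_1=q_2=2$ in (a). With $w=(p_3,q_3)$ and $w'=(x_+,0)$, replace the third chain by
\[0,\ w,\ 2w,\ \dots,\ (j+1)w,\ w'+jw,\ \dots,\ w'+w,\ w'.\]
The steps $\pm w$ and $w'-w$ are primitive, so this is a seed with $s=2j$. The new relations follow from the old ones, so its group is $\Gamma$.

\smallskip\noindent\emph{(c) The groups $D(n,m)$.}
Take $\iota=m$, $\beta_3=0$ and $x_-=1$. The first two chains have one inner point each. For odd $m$ we take $\beta_1=\beta_2=m/2$ and the vectors $(\pm1,0,2)$. For even $m$ we take $\beta_{1,2}=(m\mp1)/2$ and the vectors $(0,\pm1,2)$. In both cases (S2) holds for these chains whenever $x_+$ is prime to $m$.

Put $q_j=n(1+(j-1)m)$. For $s=0$ the only inner point of the third chain is $(2,n)$. For $s\geq1$ its inner points are
\[(2,q_1),\ (3,q_2),\ \dots,\ (s+1,q_s),\ (s+2,q_s).\]
Every step but the last has $p'-p=1$ and $pq'-p'q\equiv\pm n$ modulo $m$. Since the $q_j$ are prime to $m$, we can choose $x_+\neq1$ with $x_+\equiv1$ modulo $m$ such that the last step is primitive. Then \eqref{eq:reg} holds throughout.

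If $k\ge2$, then $e>0$ or there is a flat step, so $t=1$. If $k=1$, then $n$ is odd, and by (a) we may assume that $m$ is odd. In this case we choose $x_+$ even in addition. Then $\ell$ is odd and $\nu=2$, so again $t=1$ by Lemma~\ref{lem:transfer}.

The remaining relations are $z^m=b_3^n=b_1b_2b_3=1$, together with $b_1^2=b_2^2=1$ for odd $m$ and $b_1^{-2}=b_2^2=z$ for even $m$. For odd $m$ this presents the product of $\ZZ_m$ and the dihedral group of order $2n$. For even $m$, eliminating $b_1$ and $z$ leaves $b_2^{2m}=b_3^n=1$ and $b_2b_3b_2^{-1}=b_3^{-1}$. In both cases the group is $D(n,m)$. This completes classes I and II.

\smallskip\noindent\emph{(d) Class IV.}
According to the group, let $(\mu_1,\mu_2,\mu_3)$ be $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. We have $0\le s\le3$. So we can write $s=\epsilon_1+\epsilon_2+\epsilon_3$ with $\epsilon_i\in\{0,1\}$, and $\epsilon_i=\epsilon_j$ whenever $\gcd(\mu_i,\mu_j)>1$. Take $\iota=m$ and $x_-=1$. The $i$-th chain has the inner point $(2,\mu_i)$, followed by $(3,\mu_i)$ if $\epsilon_i=1$. Since $k\geq2$, the group will satisfy $t=1$.

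Suppose that $3\nmid m$. Then $m$ is prime to all $\mu_i$. Take $\beta=(m,0,0)$ and choose $x_+\neq1$ with
\[x_+\equiv1\pmod m,\qquad x_+\equiv1+\epsilon_i\pmod{\mu_i}\quad(i=1,2,3).\]
Then \eqref{eq:reg} holds. The group is the product of $\ZZ_m$ with $A_4$, $S_4$ or $A_5$, as required.

Suppose that $3\mid m$, so that $\Gamma=\ZZ_2^2\rtimes\ZZ_{3m}$ and the triple is $(2,3,3)$. Take $\beta=(m,-\frac13,\frac13)$ and drop the congruences for $i=2,3$. The first chain satisfies \eqref{eq:reg} as before. The inner vectors of the other two chains are $(p,m\pm1,3)$. They satisfy (S2), since $x_-$ and $x_+$ are prime to $m$ and $m\pm1$ is prime to $3$. The relations are
\[z^m=b_1^2=b_1b_2b_3=1,\qquad b_2^{-3}=b_3^3=z,\]
so the group has order at most $12m$. Let $g$ generate $\ZZ_{3m}$ and let $a\in\ZZ_2^2$ be non-trivial. Since $(ag)^3=g^3$, the assignment $b_1\mapsto a$, $b_2\mapsto g$, $b_3\mapsto(ag)^{-1}$, $z\mapsto g^{-3}$ defines a surjection onto $\Gamma$. As $|\Gamma|=12m$, it is an isomorphism.
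\end{proof}

\begin{thebibliography}{GMSW04}

\bibitem[AH06]{AH} K.~Altmann and J.~Hausen, \emph{Polyhedral divisors and algebraic torus actions}, Math. Ann. 334 (2006), 557--607.

\bibitem[BG08]{BG} C.~P. Boyer and K.~Galicki, \emph{Sasakian geometry}, Oxford University Press, 2008.

\bibitem[CFO08]{CFO} K.~Cho, A.~Futaki and H.~Ono, \emph{Uniqueness and examples of compact toric Sasaki-Einstein metrics}, Comm. Math. Phys. 277 (2008), 439--458.

\bibitem[CS19]{CS} T.~C. Collins and G.~Sz\'ekelyhidi, \emph{Sasaki-Einstein metrics and K-stability}, Geom. Topol. 23 (2019), 1339--1413.

\bibitem[DS17]{DS} S.~Donaldson and S.~Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017), 327--371.

\bibitem[Ebi70]{Eb} D.~G. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. 15 (1970), 11--40.

\bibitem[FOW09]{FOW} A.~Futaki, H.~Ono and G.~Wang, \emph{Transverse K\"ahler geometry of Sasaki manifolds and toric Sasaki-Einstein manifolds}, J. Differential Geom. 83 (2009), 585--635.

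\bibitem[Gal79]{Ga} S.~Gallot, \emph{\'Equations diff\'erentielles caract\'eristiques de la sph\`ere}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 235--267.

\bibitem[GMSW04]{GMSW} J.~P. Gauntlett, D.~Martelli, J.~Sparks and D.~Waldram, \emph{Sasaki-Einstein metrics on $S^2\times S^3$}, Adv. Theor. Math. Phys. 8 (2004), 711--734.

\bibitem[IS17]{IS} N.~Ilten and H.~S\"u\ss, \emph{K-stability for Fano manifolds with torus action of complexity $1$}, Duke Math. J. 166 (2017), 177--204.

\bibitem[Kar99]{Ka} Y.~Karshon, \emph{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. 141 (1999), no.~672.

\bibitem[LLM17]{LLM} A.~Laface, A.~Liendo and J.~Moraga, \emph{Fundamental group of log terminal $\mathbb T$-varieties}, arXiv:1712.02172.

\bibitem[LS13]{LS} A.~Liendo and H.~S\"u\ss, \emph{Normal singularities with torus actions}, Tohoku Math. J. 65 (2013), 105--130.

\bibitem[MSY08]{MSY} D.~Martelli, J.~Sparks and S.-T. Yau, \emph{Sasaki-Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008), 611--673.

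\bibitem[Mil57]{Mi} J.~Milnor, \emph{Groups which act on $S^n$ without fixed points}, Amer. J. Math. 79 (1957), 623--630.

\bibitem[NS12]{NS} Y.~Nitta and K.~Sekiya, \emph{Uniqueness of Sasaki-Einstein metrics}, Tohoku Math. J. 64 (2012), 453--468.

\bibitem[Noz09]{No} H.~Nozawa, \emph{Five dimensional K-contact manifolds of rank $2$}, arXiv:0907.0208.

\bibitem[Orl72]{Or} P.~Orlik, \emph{Seifert manifolds}, Lecture Notes in Mathematics 291, Springer, 1972.

\bibitem[PS11]{PS} L.~Petersen and H.~S\"u\ss, \emph{Torus invariant divisors}, Israel J. Math. 182 (2011), 481--504.

\bibitem[Ser97]{Se} J.-P. Serre, \emph{Lectures on the Mordell-Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem[S\"u\ss13]{Su13} H.~S\"u\ss, \emph{K\"ahler-Einstein metrics on symmetric Fano $T$-varieties}, Adv. Math. 246 (2013), 100--113.

\bibitem[S\"u\ss18]{Su} H.~S\"u\ss, \emph{On irregular Sasaki-Einstein metrics in dimension $5$}, arXiv:1806.00285.

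\bibitem[vC12]{vC} C.~van Coevering, \emph{Stability of Sasaki-extremal metrics under complex deformations}, arXiv:1204.1630.

\end{thebibliography}
\end{document}
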